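\documentclass[]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ol}{\overline}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{q}[equation]{Question}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
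\newtheorem{ex}[equation]{Example}

\begin{document}

\title[The Bass-Tate conjecture in large degrees]
{The Bass-Tate conjecture in large degrees for fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field of transcendence degree $d$ over a finite field. The Bass-Tate
conjecture predicts that the Milnor $K$-group $K_n^M(F)=\CH^n(\Spec(F),n)$ is torsion
for $n>d$. Already for $F=\F_p(x,y,z)$, this does not seem to have been known for any
value of $n$. We prove, unconditionally, that $K_n^M(F)=0$ for all $n\ge 2^{d+3}$.
Thus the conjecture holds for every such field in all but finitely many degrees.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper concerns the following conjecture, which goes back to a question of Bass and
Tate~\cite{BT}.

\begin{conj}\label{BTC}
Let $F$ be a field of finite transcendence degree $d$ over $\F_p$. Then
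\[
K_n^M(F)=\CH^n(\Spec(F),n)=H^n_{\M}(F,\Z(n))
\]
is a torsion group for every $n>d$.
\end{conj}

Iterated tame symbols show that the inequality cannot be relaxed. There are two reasons
to expect the conjecture to hold.

\medskip
The first comes from the cycle class map at the generic point of a $d$-dimensional
variety $X$ over $\ol{\F}_p$,
\[
K_n^M\big(\ol{\F}_p(X)\big)\otimes\Q_\ell\to
\varinjlim_{U\subset X}H^n_{\text{\rm \'et}}(U,\Q_\ell(n)).
\]
The Beilinson-Hodge conjecture and its $\ell$-adic analogue describe the image of maps of
this kind. Over $\ol{\F}_p$ one also expects the kernel to vanish. For $n>d$ the target is
zero by the affine Lefschetz theorem, so in this range injectivity is
Conjecture~\ref{BTC}.

\medskip
The second comes from the Bloch-Beilinson filtration. A symbol of length $n$ is a product
of $n$ extension classes, and the conjectural category of mixed motives over $F$ should
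have cohomological dimension at most $d$. Even the finiteness of this dimension would
force an affirmative answer to the next question.

\begin{q}\label{WQ}
For $F$ as in Conjecture~\ref{BTC}, is $K_n^M(F)$ torsion for all sufficiently large $n$?
\end{q}

As far as we know, this was open for every $d\ge3$, and for $d=2$ no bound independent of
$F$ was available (see \S\ref{S3}). We settle Question~\ref{WQ}, with integral
coefficients and with a bound that depends only on $d$.

\begin{mainthm}
If $F$ has transcendence degree $d$ over $\F_p$, then $K_n^M(F)=0$ for all
$n\ge 6\cdot2^d+3d-2$, and in particular for all $n\ge 2^{d+3}$.
\end{mainthm}

This is not the whole of Conjecture~\ref{BTC}. For $d\ge2$ the degrees between $d+1$ and
our bound remain open, and we prove nothing in characteristic zero.

\medskip
The method resembles an argument of de Jeu, Lewis and Patel~\cite[\S6.1]{dJLP}. To
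study the cycle class map over the generic point of a product of curves, they write the
diagonal as a tensor product of sums of projectors, expand it, and treat the summands one
at a time. For a given summand, some of the factors are moved from the base to the fibre,
which leaves the same problem for a shorter product. We use none
of their results or conjectural hypotheses. Our proof has two parts.

\medskip
\noindent
1. The product of curves is analogous to a product $V^n$ of linear systems over a large
finite field $\F_q$. Chow groups are analogous to real-valued functions on this finite set,
and the projector attached to a point to averaging. A syzygy $\sum s_it_i=0$ gives the
relation $\{s_1t_1,\dots,s_nt_n\}=0$. Its $2^n$ terms define $2^n$ correspondences on
$V^n$, and we show that each of them is within $O(q^{-1/2})$ of a K\"unneth projector. The
factors that a correspondence leaves fixed are absorbed into the coefficients, so that only
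one estimate has to be proved. The projectors are now orthogonal, and positivity does the
work that the Bloch-Beilinson filtration does in~\cite{dJLP}. The outcome is that a long
symbol with general entries is torsion.

\medskip
\noindent
2. An arbitrary symbol is put in general position on an alteration. Further syzygies then
trade its entries for general members of a linear system.

\medskip
Proving a vanishing theorem with real coefficients from a spectral gap at large $q$ is an
idea of Garland~\cite{Ga2}. The decomposition of functions on a product by averaging
operators is due to Hoeffding~\cite{Ho}. The first part is Theorem~\ref{MT0}, and the
theorem above is obtained in Theorems~\ref{MT1} and~\ref{MT2}.

\section{Notation}\label{S2}

\noindent
$\bullet_0$ We fix a prime $p$ and put $k=\ol{\F}_p$. Varieties are integral. For an
abelian group $A$ we write $A_\Q=A\otimes\Q$. For $d\ge0$ we put
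\[
m_d=2^{d+1}-1,\qquad n_d=3m_d+3d+1=6\cdot 2^d+3d-2 .
\]
One has $d+3\le n_d\le 2^{d+3}$.

\medskip
\noindent
$\bullet_1$ We put $[n]=\{1,\dots,n\}$. If $s,t$ are $n$-tuples and $J\subseteq[n]$, then
$J^c$ is the complement of $J$, $s_J=(s_i)_{i\in J}$, and $s*_Jt$ is the $n$-tuple with
$i$-th entry $t_i$ for $i\in J$ and $s_i$ for $i\notin J$.

\medskip
\noindent
$\bullet_2$ For a field $F$ and $s\in(F^\times)^n$, we write $\{s\}=\{s_1,\dots,s_n\}$ for
the symbol in $K_n^M(F)$. This group is identified with $\CH^n(\Spec(F),n)$
by~\cite{NS},~\cite{To}. The ring $K^M_*(F)$ is graded commutative, so symbols are
alternating in $K_*^M(F)_\Q$. If $F'/F$ is algebraic, then
$K_n^M(F)_\Q\to K_n^M(F')_\Q$ is injective, by the transfer~\cite{BT}.

\medskip
\noindent
$\bullet_3$ By~\cite[Lemma~1.3]{Mi}, one has $\{a_1,\dots,a_n\}=0$ whenever
$a_1+\cdots+a_n=0$. Taking $a_i=s_it_i$ and expanding gives
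\begin{equation}\label{REL}
\sum_{J\subseteq[n]}\{s*_Jt\}=0\qquad\text{for all } s,t\in(F^\times)^n
\text{ with }\sum_{i=1}^n s_it_i=0 .
\end{equation}

\medskip
\noindent
$\bullet_4$ Let $V,E$ be finite dimensional vector spaces over a field, with a symmetric
bilinear map $V\times V\to E$, written as a product. Let $1\le m\le n$. We call $s\in V^n$
\emph{$m$-good} if all $s_i$ are non-zero and
\[
\sum_{i\in I}s_iV=E\qquad\text{for every } I\subseteq[n]\text{ with }|I|=m .
\]
This condition is Zariski open, and is unaffected by extending the ground field. We put
$s^\perp=\{t\in V^n\mid\sum s_it_i=0\}$.

\section{What is known}\label{S3}

This section is for orientation, and the proofs do not depend on it.

Conjecture~\ref{BTC} is trivial for $d=0$. For a global function field, Bass and
Tate~\cite{BT} showed that $K_2^M$ is torsion and that $K_n^M=0$ for $n\ge3$. In
characteristic zero one replaces $d$ by $d+1$, and the case of number fields is due to
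Garland~\cite{Ga1}.

For arbitrary $d$, Geisser~\cite{Ge} deduced Conjecture~\ref{BTC} from the Tate conjecture
together with the agreement of rational and numerical equivalence, both assumed for all
smooth projective varieties over finite fields. For the resulting conjectural description
of Milnor $K$-groups by Galois invariant classes, see~\cite[\S4]{BS}. The
preprint~\cite{Ka2} deals with the image of the cycle class map, whereas our concern is its
kernel.

The unconditional results that we know for $d\ge2$ are of two kinds.

\begin{ex}
Soul\'e~\cite{So} and Kahn~\cite{Ka1} use the Frobenius endomorphism to prove vanishing
theorems for the rational motivic cohomology of products of curves, and of related
varieties of abelian type. By localization, these give Conjecture~\ref{BTC} for the
function field of a surface dominated by a product of curves. The Tate conjecture for
abelian varieties over finite fields, announced in~\cite{OA}, enlarges the scope
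of~\cite{Ka1}. However, passing to the generic point of a threefold brings in all the
surfaces on it, and these are not known to be of abelian type.
\end{ex}

\begin{ex}
Let $F/F_0$ be separable of degree $e$. Becher~\cite{Be} showed that $K_*^M(F)$ is
generated over $K_*^M(F_0)$ in degrees at most $\log_2e$. For $F_0=\F_p(x,y)$ it follows
that $K_n^M(F)$ is torsion when $n\ge3+\log_2e$. This answers Question~\ref{WQ} for each
finitely generated field with $d=2$, but the bound grows with $e$. Now Milnor's exact
sequence~\cite[Theorem~2.3]{Mi}
\[
0\to K^M_{n+1}(F_0)\to K^M_{n+1}(F_0(z))\to\bigoplus_{P}K_n^M\big(F_0[z]/(P)\big)\to0,
\]
where $P$ runs through the monic irreducible polynomials, involves extensions of every
degree at once. So this approach does not show that $K_n^M(\F_p(x,y,z))$ is torsion for
any~$n$.
\end{ex}

\section{The generic case and averaging}\label{S4}

\subsection{A functional equation over a finite field}
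We first study the relation~\eqref{REL} as an equation for an unknown function.

\begin{prop}\label{FE}
Let $m\ge1$, $n\ge3m$ and $e\ge0$. There is a number $q_0$, depending only on $n$ and $e$,
with the following property. Let $q\ge q_0$, and let $V\times V\to E$ be as in
$\bullet_4$, over $\F_q$, with $\dim E\le e$. Let $U\subseteq V^n$ be the set of $m$-good
tuples, and put
\[
\RR=\big\{(s,t)\ \big|\ t\in s^\perp,\ \ s*_Jt\in U\text{ for all }J\subseteq[n]\big\}.
\]
If $f:U\to\R$ satisfies
\begin{equation}\label{FEq}
\sum_{J\subseteq[n]}f(s*_Jt)=0\qquad\text{for all }(s,t)\in\RR,
\end{equation}
then $f=0$.
\end{prop}

Some preparation is needed. Throughout this subsection, implied constants depend only on
upper bounds for $n$ and $\dim E$. We may assume that $U\ne\emptyset$. Functions on $U$ are
extended by zero to $V^n$, and $\langle f,g\rangle=\sum_sf(s)g(s)$.

On the space $\R^V$ of functions on $V$, let $\pi_0$ be the orthogonal projector onto the
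constants, and let $\pi_1=\id-\pi_0$. The identity of $\R^{V^n}=(\R^V)^{\otimes n}$ has the
K\"unneth decomposition $\bigotimes_{i=1}^n(\pi_0+\pi_1)$. For $J\subseteq[n]$, let $\Pi_J$
be the projector that is $\pi_0$ on the factors in $J$ and the identity on the others. Then
$\sum_J\Pi_J=\bigotimes_{i=1}^n(2\pi_0+\pi_1)$ acts on each K\"unneth summand by a scalar
$2^j\ge 1$. Hence
\begin{equation}\label{POS}
\sum_{J\subseteq[n]}\langle f,\Pi_Jf\rangle\ \ge\ \|f\|^2 .
\end{equation}
We shall compare the terms of~\eqref{FEq} with those of~\eqref{POS}.

Call a linear subspace $\Lambda\subseteq V^n$ \emph{large} if it projects onto $V^I$ for
every $I\subseteq[n]$ with $|I|=m$.

\begin{lemma}\label{DENS}
Let $s\in U$, and let $\Lambda$ be large. For all but a proportion $O(q^{-1})$ of the
$t\in\Lambda$, all the tuples $s*_Jt$ lie in $U$. In particular,
$|\Lambda\cap U|=(1-O(q^{-1}))|\Lambda|$.
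\end{lemma}

\begin{proof}
Fix $I$ with $|I|=m$. A point $u\in V^I$ defines a linear map $V^I\to E$,
$v\mapsto\sum u_iv_i$. Choose a minor of size $\dim E$ of this map that is non-zero at
$u=s_I$. For each $i\in I$, choose a coordinate of $u_i$ that is non-zero at $s_i$. Let
$\Phi_I$ be the product of the minor and these coordinates. It is a polynomial on $V^I$ of
degree at most $\dim E+m$, and $u\in V^n$ is $m$-good as soon as $\Phi_I(u_I)\ne0$ for
all~$I$.

For given $I$ and $J$, the polynomial $t\mapsto\Phi_I\big((s*_Jt)_I\big)$ is not
identically zero on $\Lambda$, because $\Lambda$ contains a $t$ with $t_I=s_I$. By the
Schwartz-Zippel lemma, a non-zero polynomial of degree $\delta$ on an $\F_q$-vector space
vanishes on a proportion at most $\delta/q$ of it. There are at most $4^n$ pairs $(I,J)$,
which gives the first assertion. For the second, take $J=[n]$.
\end{proof}

Put
\[
N=|V|^n,\qquad D=|V|^n/|E| .
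\]
For $s\in U$, the space $s^\perp$ has $D$ elements. It is large, since any $t_I$ with
$|I|=m$ can be completed to a syzygy by using the $n-m\ge m$ remaining entries of $s$.

\begin{lemma}\label{MIX}
For every real function $f$ supported on $U$,
\[
\frac1D\sum_{s\in V^n}\sum_{t\in s^\perp}f(s)f(t)
=\frac1N\Big(\sum_{s\in V^n}f(s)\Big)^2+O(q^{-1/2})\|f\|^2 .
\]
\end{lemma}

\begin{proof}
Define symmetric matrices $T$ and $P$, with rows and columns indexed by $U$, by
\[
T(s,t)=\begin{cases}1/D&\text{if }t\in s^\perp,\\0&\text{otherwise,}\end{cases}
\qquad P(s,t)=1/N .
\]
It suffices to show that $T-P$ has operator norm $O(q^{-1/2})$.

Apply Lemma~\ref{DENS} to $V^n$ and to the spaces $s^\perp$. It shows that
$|U|=(1-O(q^{-1}))N$, and that every row sum of $T$ lies between $1-O(q^{-1})$ and $1$. So
every entry of $TP$, $PT$ and $P^2$ equals $(1+O(q^{-1}))/N$, and
\begin{equation}\label{SQ}
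(T-P)^2(s,s')=T^2(s,s')-\frac1N+O\Big(\frac1{qN}\Big),\qquad
T^2(s,s')=\frac{|s^\perp\cap s'^\perp\cap U|}{D^2}.
\end{equation}

Fix $s\in U$. Call $s'\in V^n$ \emph{transverse} if, for every $I$ with $|I|=m$, the map
\begin{equation}\label{TWO}
V^{I^c}\to E\oplus E,\qquad
t\mapsto\Big(\sum_{i\notin I}s_it_i,\ \sum_{i\notin I}s_i't_i\Big)
\end{equation}
is surjective. For a given $I$, this map is surjective for at least one $s'$. Indeed, as
$n\ge3m$, there are disjoint subsets $I_1,I_2\subseteq I^c$ of size $m$. Take $s'_i=s_i$ for
$i\in I_1$ and $s'_i=0$ otherwise. We can then prescribe the second component
of~\eqref{TWO} by choosing $t_{I_1}$, and afterwards the first by choosing $t_{I_2}$. So some
minor of~\eqref{TWO} of size $2\dim E$ is a non-zero polynomial in $s'$, of degree at most
$\dim E$. It follows that all but $O(N/q)$ of the $s'$ are transverse.

If $s'\in U$ is transverse, then $s^\perp\cap s'^\perp$ is large and has $N/|E|^2=D^2/N$
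elements. Lemma~\ref{DENS} then gives $T^2(s,s')=(1-O(q^{-1}))/N$. Thus the transverse
$s'\in U$ contribute $1-O(q^{-1})$ to the sum of row $s$ of $T^2$. That row has
non-negative entries and sum at most $1$, so its remaining entries add up to $O(q^{-1})$.
Together with~\eqref{SQ}, this yields
\[
\sum_{s'\in U}\big|(T-P)^2(s,s')\big|=O(q^{-1})\qquad\text{for every }s\in U .
\]
Hence all eigenvalues of $(T-P)^2$ are $O(q^{-1})$. Since $T-P$ is symmetric, its norm is
$O(q^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{FE}]
For $J\subseteq[n]$ put
\[
A_J=\frac1D\sum_{(s,t)\in\RR}f(s)f(s*_Jt),\qquad
B_J=\frac1D\sum_{s\in V^n}\sum_{t\in s^\perp}f(s)f(s*_Jt).
\]
By~\eqref{FEq}, $\sum_JA_J=0$.

We first compare $A_J$ with $B_J$. Let $\RR'$ be the set of pairs $(s,t)\notin\RR$ with
$t\in s^\perp$. Exchanging $s_i$ and $t_i$ for all $i\in J$ is an involution of $\RR'$,
because the product is symmetric and the exchange permutes the $2^n$ tuples that occur in
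the definition of $\RR$. This involution interchanges $s$ and $s*_Jt$. Therefore
\begin{equation}\label{AB}
|A_J-B_J|\le\frac1D\sum_{\RR'}\frac{f(s)^2+f(s*_Jt)^2}2
=\frac1D\sum_{\RR'}f(s)^2=O(q^{-1})\|f\|^2,
\end{equation}
where the last step is Lemma~\ref{DENS} for $s\in U$ and $\Lambda=s^\perp$.

Next we compute $B_J$, by absorbing the factors outside $J$ into the coefficients. Let
$c=|J^c|$. For $a\in V^{J^c}$ put
\[
E_a=E\Big/\sum_{i\notin J}a_iV,
\]
and let $f_a$ be the function on $V^J$ obtained from $f$ by fixing the entries outside $J$
to be $a$. Suppose that $s_{J^c}=a$, $s_J=u$ and $t_J=v$ are given. If $\sum_{i\in J}u_iv_i$
vanishes in $E_a$, then exactly $|V|^c|E_a|/|E|$ choices of $t_{J^c}$ give $t\in s^\perp$.
Otherwise none does. Hence $B_J=\sum_aB_{J,a}$, where
\[
B_{J,a}=\frac{|E_a|}{|V|^{|J|}}
\sum_{\substack{u,v\in V^J\\ \sum u_iv_i=0\text{ in }E_a}}f_a(u)f_a(v).
\]
We claim that
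\begin{equation}\label{SL}
B_{J,a}=\frac1{|V|^{|J|}}\Big(\sum_{u\in V^J}f_a(u)\Big)^2+O(q^{-1/2})\|f_a\|^2 .
\end{equation}
We may assume that $f_a\ne0$. If $c\ge m$, then $E_a=0$, and~\eqref{SL} holds with no error
term. If $c<m$, then $f_a$ is supported on tuples that are $(m-c)$-good for the product
$V\times V\to E_a$. Their length is $n-c\ge3(m-c)$, so~\eqref{SL} is Lemma~\ref{MIX} for
this product.

Summing~\eqref{SL} over $a$ gives $B_J=\langle f,\Pi_Jf\rangle+O(q^{-1/2})\|f\|^2$.
With~\eqref{AB} and~\eqref{POS} we arrive at
\[
0=\sum_JA_J\ \ge\ \big(1-O(q^{-1/2})\big)\|f\|^2 ,
\]
and so $f=0$ once $q$ is large enough.
\end{proof}

\subsection{Symbols with general entries}

\begin{thm}\label{MT0}
Let $F$ be a field containing $k$, and let $V,E\subseteq F$ be finite dimensional
$k$-subspaces with $V\cdot V\subseteq E$. If $n\ge3m$ and $s\in V^n$ is $m$-good, then
$\{s\}=0$ in $K_n^M(F)_\Q$.
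\end{thm}

\begin{proof}
It is enough to show that $\omega(\{s\})=0$ for every homomorphism
$\omega:K_n^M(F)\to\Q$. Choose bases of $V$ and $E$, and take $q_0$ from
Proposition~\ref{FE} with $e=\dim E$. Choose $\F_q\subset k$, with $q\ge q_0$, containing
the coordinates of the $s_i$ and the structure constants of the product $V\times V\to E$.
Let $V_q,E_q\subset F$ be the $\F_q$-spans of the two bases. Then $s$ is $m$-good for
$V_q\times V_q\to E_q$. By~\eqref{REL}, the function $f(u)=\omega(\{u\})$ on the $m$-good
tuples in $V_q^n$ satisfies~\eqref{FEq}. Hence $f=0$.
\end{proof}

\begin{rmk}
Nothing is known in advance about the size of $\omega$. The argument works because all
$2^n$ terms of~\eqref{FEq} are values of one function on one finite set, so that every
error is measured by the same norm $\|f\|$.
\end{rmk}

\section{Generalities}\label{S5}

To apply Theorem~\ref{MT0}, we need symbols whose entries have few common zeros, and linear
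systems that contain $m$-good tuples with $m$ depending only on the dimension. We take these
in turn.

\begin{prop}\label{GP}
Let $F$ be an algebraically closed field of transcendence degree $d\ge1$ over $k$, and let
$n\ge1$. Then $K_n^M(F)_\Q$ is spanned by the symbols $\{s_1/\sigma,\dots,s_n/\sigma\}$
arising from the following data:
\begin{enumerate}
\item[(i)] a projective variety $Y/k$ with $k(Y)\subset F$, and a finite surjective morphism
$\pi:Y\to(\PP^1)^d$;
\item[(ii)] non-zero sections $\sigma,s_1,\dots,s_n$ of $L=\pi^*\OO(1,\dots,1)$, such that
at most $3d$ of the $s_i$ vanish at any one point of $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f_1,\dots,f_n\in F^\times$. They lie in the function field of a projective variety of
dimension $d$. By de Jong's theorem on alterations~\cite[Theorem~4.1]{dJ}, there is a smooth
projective variety $X/k$ of dimension $d$, with $f_1,\dots,f_n\in k(X)\subset F$, such that
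their divisors are supported on a strict normal crossing divisor with components
$D_1,\dots,D_r$.

The subspace of $\Pic(X)_\Q$ spanned by the $D_i$ and an ample class has a basis
$P_1,\dots,P_\rho$ of very ample classes. Write $[D_i]=\sum_jc_{ij}P_j$ with $c_{ij}\in\Q$.
By Bertini's theorem we can choose smooth divisors $G_{ij}\in|P_j|$, for $0\le i\le r$ and
$1\le j\le\rho$, so that $\sum D_i+\sum G_{ij}$ is reduced with strict normal crossings.
Consider the $\Q$-divisors
\begin{equation}\label{GEN}
D_i-\sum_jc_{ij}G_{ij},\qquad G_{ij}-G_{i-1,j}\qquad(1\le i\le r,\ 1\le j\le\rho).
\end{equation}
They are trivial in $\Pic(X)_\Q$, so suitable positive multiples of them are the divisors of
functions $g_1,\dots,g_w$. Each $D_i$ and each $G_{ij}$ occurs in at most three of them.

Modulo the divisors~\eqref{GEN}, any combination of the $D_i$ is a combination of
$G_{01},\dots,G_{0\rho}$, and these are independent in $\Pic(X)_\Q$. So each $\dv(f_i)$ is a
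rational combination of the $\dv(g_a)$. As $k^\times$ is torsion, $f_i$ lies in the span of
the $g_a$ in $k(X)^\times_\Q$. Since symbols are alternating, $\{f_1,\dots,f_n\}$ is a
rational combination of symbols $\{g_{a_1},\dots,g_{a_n}\}$ with $a_1<\cdots<a_n$.

Let $Z_a$ and $Z_a'$ be the divisors of zeros and of poles of $g_a$. Choose a very ample line
bundle $L_X$ such that every $L_X(-Z_a)$ is very ample. Choose smooth members
$H_a\in|L_X(-Z_a)|$ so that $\sum D_i+\sum G_{ij}+\sum H_a$ is still reduced with strict
normal crossings. Then $g_a=y_a/y_a'$, where $y_a$ and $y_a'$ are sections of $L_X$ with
divisors $Z_a+H_a$ and $Z_a'+H_a$. Fix a non-zero section $\sigma$ of $L_X$. By
multilinearity,
\[
\{g_{a_1},\dots,g_{a_n}\}=\sum\pm\{s_1/\sigma,\dots,s_n/\sigma\},
\]
where each $s_i$ is $y_{a_i}$ or $y'_{a_i}$. A point of $X$ lies on at most $d$ of the
divisors $D_i$, $G_{ij}$, $H_a$. Each of these occurs in $Z_a+Z_a'+H_a$ for at most three
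values of $a$. Since the $a_i$ are distinct, at most $3d$ of the $s_i$ vanish at that point.

Finally, $d+1$ general sections of $L_X$ define a finite surjective morphism $X\to\PP^d$.
The quotient map $(\PP^1)^d\to\operatorname{Sym}^d\PP^1=\PP^d$ is finite and surjective, and
pulls $\OO(1)$ back to $\OO(1,\dots,1)$. Let $Y$ be an irreducible component of
$X\times_{\PP^d}(\PP^1)^d$ that dominates $X$, with its reduced structure, and embed $k(Y)$
in $F$ over $k(X)$. Then $L_X$ pulls back to $L$, and the pullbacks of $\sigma$ and the $s_i$
satisfy~(ii).
\end{proof}

Let $S_a^{(j)}$ be the space of polynomials in $x_1,\dots,x_j$ over $k$ that have degree at
most $a$ in each variable. Thus $S_a^{(d)}=H^0((\PP^1)^d,\OO(a,\dots,a))$. The cyclic pattern
in the next proof is the one used to cover a torus by cubes (cf.~\cite{MT}).

\begin{lemma}\label{INT}
Let $M\ge1$ and $N=2^dM$. For $0\le j\le d$ there are $2^{j+1}-1$ elements
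$g_i\in S_N^{(j)}$ such that
\begin{equation}\label{SPAN}
\sum_ig_i\,S^{(j)}_{N-M}=S^{(j)}_{2N-M}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$, take the constant $1$. For $j\ge1$, put $l=2^j-1$ and
$b=N/2^j$, so that $N=(l+1)b$ and $b\ge M$. In $j-1$ variables, \eqref{SPAN} is a non-empty
open condition on $l$-tuples. As $k$ is infinite, there are elements $h_i\in S_N^{(j-1)}$,
indexed by $i\in\Z/(2l+1)$, any $l$ of which satisfy it.

Choose disjoint subsets $C_i\subset k$ of size $b$, also indexed by $\Z/(2l+1)$. Their union
$C$ has $2N-b$ elements. Put
\[
\phi_i=\prod_{\gamma\in C_i\cup\cdots\cup C_{i+l}}(x_j-\gamma),\qquad
\lambda_\alpha=\prod_{\gamma\in C,\ \gamma\ne\alpha}(x_j-\gamma)\quad(\alpha\in C).
\]
Then $\phi_i$ has degree $N$, and we take $g_i=h_i\phi_i$. By Lagrange interpolation, the
$\lambda_\alpha$ span the polynomials in $x_j$ of degree at most $2N-b-1$.

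For a given $\alpha$, exactly $l$ of the $\phi_i$ do not vanish at $\alpha$. Each of these
divides $\lambda_\alpha$, with quotient of degree $N-b-1$. Using the corresponding $l$
elements $h_i$, we see that the left side of~\eqref{SPAN} contains
$x_j^r\lambda_\alpha S^{(j-1)}_{2N-M}$ for $0\le r\le b+1-M$. As $\alpha$ and $r$ vary, these
spaces span $S^{(j)}_{2N-M}$.
\end{proof}

\section{Main results}\label{S6}

\begin{thm}\label{MT1}
Let $F$ be a field of transcendence degree $d$ over $\F_p$. Then $K_n^M(F)_\Q=0$ for all
$n\ge n_d$.
\end{thm}

If $d=0$, then $F^\times$ is torsion and there is nothing to prove. So let $d\ge1$. By
$\bullet_2$ we may assume that $F$ is algebraically closed. It then suffices to treat one of
the symbols in Proposition~\ref{GP}, and we fix the corresponding $Y$, $L$ and $\sigma$. Put
\[
V_a=\sigma^{-a}H^0(Y,L^a)\subset F,
\]
and from now on write $s_i\in V_1$ for $s_i/\sigma$. Let $S_a\subseteq V_a$ be the image of
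$S_a^{(d)}$.

Any $3d+1$ of the $s_i$ generate the ample line bundle $L$, and so does $S_1$. By Serre's
vanishing theorem there is an $M\ge1$ such that, for all $a\ge M$,
\begin{equation}\label{SER}
S_1V_a=V_{a+1},\qquad\text{and}\qquad
\sum_{i\in I}s_iV_a=V_{a+1}\ \text{ whenever }|I|\ge3d+1 .
\end{equation}
Put $N=2^dM$, $V=V_N$, $E=V_{2N}$ and $m=m_d$. Lemma~\ref{INT} provides
$g_1,\dots,g_m\in S_N\subseteq V$ with
\[
E=S_{2N-M}V_M=\sum_ig_iS_{N-M}V_M\subseteq\sum_ig_iV\subseteq E .
\]
So each of the finitely many open conditions defining an $m$-good tuple is non-empty, and the
$m$-good tuples form a dense open subset of $V^{3m}$.

For $0\le j\le3m$, call $u\in V^j$ \emph{extendable} if $(u,w)$ is $m$-good for some
$w\in V^{3m-j}$. The empty tuple is extendable. If $u\in V^j$ is extendable and
$j+l\le 3m$, then the $v\in V^l$ for which $(u,v)$ is extendable form a non-empty open set.

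\begin{lemma}\label{EXC}
Let $u\in V^j$ be extendable, and let $I\subseteq[n]$ satisfy $|I|\ge(3m-j)+3d+1$. Then
$\{u\}\cdot\{s_I\}=0$ in $K_*^M(F)_\Q$.
\end{lemma}

\begin{proof}
We use descending induction on $j$. If $j=3m$, then $u$ is $m$-good, and $\{u\}=0$ by
Theorem~\ref{MT0}. Suppose that $j<3m$, and consider the $k$-vector space
\[
\Lambda=\Big\{t\in V^I\ \Big|\ \sum_{i\in I}s_it_i=0\Big\}.
\]
If $J\subseteq I$ and $|J|\le3m-j$, then $I\setminus J$ has at least $3d+1$ elements. So the
projection $\Lambda\to V^J$ is surjective by~\eqref{SER}. Hence there is a $t\in\Lambda$ such
that $(u,t_J)$ is extendable for all such $J$. Taking $|J|=1$ shows that every $t_i$ is
non-zero. By~\eqref{REL},
\[
\{u\}\cdot\{s_I\}=\sum_{\emptyset\ne J\subseteq I}\pm\{u,t_J\}\cdot\{s_{I\setminus J}\}.
\]
The terms with $|J|\le3m-j$ vanish by the induction hypothesis, applied to $(u,t_J)$ and
$I\setminus J$. If $|J|>3m-j$, choose $J'\subset J$ with $|J'|=3m-j$. Then $(u,t_{J'})$ is
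$m$-good of length $3m$. Its symbol vanishes by Theorem~\ref{MT0}, and $\{u,t_J\}$ is a
multiple of that symbol.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT1}]
We have $n\ge n_d=3m+3d+1$, so Lemma~\ref{EXC} applies with $j=0$ and $I=[n]$. It gives
$\{s_1,\dots,s_n\}=0$ in $K_n^M(F)_\Q$.
\end{proof}

\subsection{Integral coefficients}

It remains to exclude torsion, and this follows from known theorems.

\begin{thm}\label{MT2}
Let $F$ be a field of transcendence degree $d$ over $\F_p$. Then $K_n^M(F)=0$ for all
$n\ge n_d$.
\end{thm}

\begin{proof}
The group is torsion by Theorem~\ref{MT1}. The Milnor $K$-groups of a field of characteristic
$p$ have no $p$-torsion, by Izhboldin~\cite{Iz}. For a prime $\ell\ne p$ there is an exact
sequence
\[
H^{n-1}_{\M}(F,\Z/\ell(n))\to K_n^M(F)\xrightarrow{\ \ell\ }K_n^M(F).
\]
By the norm residue theorem in its Beilinson-Lichtenbaum form~\cite{Vo}, one has
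$H^i_{\M}(F,\Z/\ell(n))\simeq H^i_{\text{\rm \'et}}(F,\mu_\ell^{\otimes n})$ for $i\le n$.
The $\ell$-cohomological dimension of $F$ is at most $d+1$~\cite[II, \S4.2]{Se}, while
$n-1\ge d+2$. So the first term of the sequence is zero, and there is no $\ell$-torsion
either.
\end{proof}

\begin{cor}
Let $F$ have transcendence degree $d$ over $\F_p$, and let $n\ge n_d$.
\begin{enumerate}
\item[(i)] For every quasi-projective variety $W/F$ of dimension $e$, one has
$\CH^{e+n}(W,n)=0$.
\item[(ii)] If $F$ is infinite, then $H_n(\GL_{n-1}(F),\Z)\to H_n(\GL_n(F),\Z)$ is
surjective.
\item[(iii)] The Milnor $K$-sheaf $\mathcal K_n^M$ is zero on every smooth variety of
dimension $d$ over~$k$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), the group is generated by closed points of $W\times\Delta^n$ that miss all proper
faces. It is therefore a quotient of $\bigoplus_wK_n^M(F(w))$, where $w$ runs through the
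closed points of $W$, and each $F(w)$ has transcendence degree $d$. In (ii), the cokernel is
$K_n^M(F)$ by~\cite{NS}. In (iii), every stalk injects into $K_n^M$ of the function field,
by~\cite{Ke}.
\end{proof}

\begin{rmk}
An $m$-good tuple can exist only if $m\dim V\ge\dim E$. For the spaces used above, the ratio
$\dim V_{2N}/\dim V_N$ tends to $2^d$ as $N$ grows. So the order of magnitude of $n_d$ cannot
be improved by applying Theorem~\ref{MT0} to high powers of an ample line bundle. The first
case of Conjecture~\ref{BTC} that remains open is $d=2$, $n=3$.
\end{rmk}

\end{document}
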